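\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage{enumerate}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Area}{Area}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prp}{Proposition}
\newtheorem{df}{Definition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\begin{document}

\title[Non-positive curvature up to an additive constant]{Non-positive curvature of the Teichm\"uller metric up to an additive constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that balls in the Teichm\"uller metric which intersect in pairs have a common point once their radii are increased by $\frac12\log(6g-6+2n)$, and that logarithmic growth in the genus is necessary. It follows that points can be joined by almost geodesic paths, pairs of which satisfy Busemann's convexity inequality up to an additive constant. We identify the injective hull of Teichm\"uller space in terms of intersection numbers of curves. We also show that the metric satisfies the analogue in rank $3g-3+n$ of Gromov's four point inequality.
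\end{abstract}

\maketitle

\section{Introduction}
Let $S$ be an oriented surface of genus $g$ having $n$ punctures, and suppose that $\xi=3g-3+n\geq 1$. We write $\mc T(S)$ for its Teichm\"uller space and $d$ for the Teichm\"uller metric. The study of pairs of geodesics in $\mc T(S)$ grew out of a question about curvature: in what sense, if any, is $d$ non-positively curved? This paper gives a positive answer, for the metric $d$ itself, with an error that is additive and explicit.

Most of what is known when $\xi\geq2$ is negative. Kravetz \cite{Kr} claimed that the metric is negatively curved in the sense of Busemann. Masur \cite{Ma} refuted this by finding distinct rays from one point that remain a bounded distance apart. After further work of Masur and of Ivanov \cite{Iv}, Lenzhen and Masur \cite{LM} completed the list of the pairs of rays that diverge. The space is not Gromov hyperbolic \cite{MW}, it has non-convex balls \cite{FR}, and segments with nearby endpoints need not fellow travel \cite{Ra}.

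On the positive side, balls are quasi-convex \cite{LR}, and thin parts look like products with the sup metric \cite{Mi2}. There are also results which allow multiplicative errors. Bowditch \cite{Bo2} constructed a coarse median, and Durham, Minsky and Sisto \cite{DMS} constructed a bicombing by quasi-geodesics. The closest earlier result is due to Haettel, Hoda and Petyt \cite{HHP}. They showed that $d$ is quasi-isometric to another metric whose balls have a coarse Helly property. That property is not preserved by quasi-isometries: the plane has it for the sup norm and not for the Euclidean norm. Our main result is that the Teichm\"uller metric has it. Throughout the paper we set
$$c=\tfrac12\log (2\xi).$$

\begin{introthm}\label{helly}
Let $X_j\in\mc T(S)$ and $r_j\geq0$ be indexed by any set, and suppose that $d(X_j,X_k)\leq r_j+r_k$ for all $j,k$. Then there is $Z\in \mc T(S)$ with
$$d(Z,X_j)\leq r_j+c\quad\text{for all } j.$$
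If $g\geq1$, the statement is false with any constant smaller than $\frac18\log (g/4)$ in place of $c$.
\end{introthm}

For closed surfaces the best constant is therefore of order $\log g$. We do not determine the coefficient of $\log g$. From the Helly property we obtain a correct version of the inequality that Kravetz was after.

\begin{introthm}\label{convex}
To each pair $X,Y\in\mc T(S)$ one can assign a map $\sigma_{XY}:[0,1]\to\mc T(S)$, with $\sigma_{XY}(0)=X$ and $\sigma_{XY}(1)=Y$, such that the following hold for all $X,Y,X',Y'$ and all $s,s'$.
\begin{enumerate}[(i)]
\item $\big|\,d(\sigma_{XY}(s),\sigma_{XY}(s'))-|s-s'|\,d(X,Y)\big|\leq 2c$.
\item $d(\sigma_{XY}(s),\sigma_{X'Y'}(s))\leq (1-s)\,d(X,X')+s\,d(Y,Y')+2c$.
\item $\Ext_{\sigma_{XY}(s)}(F)\leq 2\xi\,\Ext_X(F)^{1-s}\Ext_Y(F)^s$ for every measured foliation $F$.
\item $d(\phi\,\sigma_{XY}(s),\sigma_{\phi X,\phi Y}(s))\leq 2c$ for every mapping class $\phi$.
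\end{enumerate}
\end{introthm}

When $\xi\geq 2$, Teichm\"uller geodesics do not satisfy (ii) with any constant $C$ in place of $2c$. If they did, two rays from one point at bounded distance would be at distance at most $C$. Take disjoint distinct curves $\al,\be$. The rays from a given point with vertical foliations $\al+\be$ and $\al+\e\be$ are at bounded distance by \cite{Ma}. Letting $\e\to0$, so would be the rays of $\al+\be$ and $\al$, and these diverge by \cite[Theorem B]{LM}. The next statement shows that this behavior disappears when the rays are straightened.

\begin{cor}\label{rays}
To each Teichm\"uller ray $X(t)$, with vertical foliation $F$, one can assign a map $t\mapsto X^\natural(t)$, $t\geq0$, with $X^\natural(0)=X(0)$ and
$$\big|d(X^\natural(t),X^\natural(t'))-|t-t'|\big|\leq 2c,\qquad \Ext_{X^\natural(t)}(F)\leq 2\xi\, e^{-2t}\Ext_{X(0)}(F),$$
in such a way that for any two rays and all $t$,
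$$d(X_1^\natural(t),X_2^\natural(t))\leq d(X_1(0),X_2(0))+2c+t\,\limsup_{T\to\infty}\frac{d(X_1(T),X_2(T))}{T}.$$
\end{cor}

Behind these results is a model for the Teichm\"uller metric which uses only the topology of $S$. Let $\mc S$ be the set of isotopy classes of essential simple closed curves. Let $\mc E(S)$ be the set of functions $f:\mc S\to\R$ that are pointwise minimal subject to
\begin{equation}\label{eq:admissible}
f(\al)+f(\be)\geq\log i(\al,\be)\qquad\text{for all }\al,\be\in\mc S.
\end{equation}
We give $\mc E(S)$ the sup metric.

\begin{introthm}\label{hull}
The map $X\mapsto \frac12\log\Ext_X(\cdot)$ is an isometric embedding of $\mc T(S)$ in $\mc E(S)$. It makes $\mc E(S)$ the injective hull of $\mc T(S)$, and every point of $\mc E(S)$ is within distance $c$ of $\mc T(S)$.
\end{introthm}

In particular, every minimal solution of \eqref{eq:admissible} comes from a conformal structure, up to a bounded error. Here are three consequences.

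\begin{cor}\label{three}
\begin{enumerate}[(i)]
\item A subset of $\mc T(S)$ of diameter $D$ lies in a ball of radius $D/2+c$.
\item A $1$-Lipschitz map to $\mc T(S)$ from a subset of a metric space $M$ extends to a map $\Phi:M\to\mc T(S)$ with $d(\Phi x,\Phi y)\leq d_M(x,y)+2c$.
\item Let $\Sigma$ be a finite symmetric set of mapping classes, let $X_0\in\mc T(S)$, and let
$$r>\limsup_{k\to\infty}\frac1k\max_{\phi\in\Sigma^k}d(X_0,\phi X_0).$$
Then some $X\in\mc T(S)$ satisfies $d(X,\phi X)\leq r+2c$ for all $\phi\in\Sigma$.
\end{enumerate}
\end{cor}

Our last theorem says what replaces Gromov hyperbolicity. Following J\o rgensen and Lang \cite{JL}, a metric space is called \emph{$(k,\delta)$-hyperbolic} if the following holds. For any points $x_j$ indexed by $J=\{\pm1,\dots,\pm(k+1)\}$, there is a permutation $\pi\neq-\mathrm{id}$ of $J$ with
$$\sum_{j\in J} d(x_j,x_{-j})\leq \sum_{j\in J}d(x_j,x_{\pi(j)})+2\delta .$$
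For $k=1$ this is a form of Gromov's four point condition.

\begin{introthm}\label{rank}
The Teichm\"uller metric is $(\xi,\delta)$-hyperbolic with $\delta=(\xi+1)\log(32\xi)$. It is not $(\xi-1,\delta)$-hyperbolic for any $\delta$.
\end{introthm}

The proof of Theorem~\ref{helly} runs as follows. By Kerckhoff's formula it is enough to show that any bounded family of measured foliations whose pairwise intersection numbers are at most $1$ has extremal length at most $2\xi$ on a single Riemann surface. This is Proposition~\ref{short}. For a family of $p$ weighted curves, a surface built from rectangles gives the bound $p-1$ (Lemma~\ref{rect}). To remove the dependence on $p$ we vary the weights of the curves. Since $\mc T(S)$ has dimension $2\xi$, Brouwer's theorem produces weights for which only $2\xi+1$ of the curves matter. Theorem~\ref{rank} uses the same surfaces. If it failed, one of them would carry $\xi+1$ holomorphic quadratic differentials with their areas concentrated on disjoint sets (Lemma~\ref{pairs}), and that is one too many.

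Several ingredients are borrowed. For two multicurves the rectangle construction is Thurston's \cite{Th}, and Bowditch \cite{Bo1} used it with weights to study the curve complex. The square complex dual to a larger system of curves is also well known; see \cite{AGPS} for the related problem of making one closed curve short. The space $\mc E(S)$ is modeled on the tight span of Isbell \cite{Is} and Dress \cite{Dr}, and the passage from an injective space to a bicombing follows Lang \cite{La}. For symmetric spaces with suitable Finsler metrics, Haettel \cite{Ha} proved an analogue of Theorem~\ref{helly} using John ellipsoids. Inequalities of the type in Corollary~\ref{three}(iii) are studied in \cite{BF}.

\section{Background}
\subsection{Measured foliations}
By a curve we mean an essential simple closed curve, or its isotopy class. Let $\mc{MF}$ be the space of measured foliations, including $0$. The intersection number $i$ is continuous on $\mc{MF}\times\mc{MF}$ and homogeneous in each variable. A \emph{weighted curve} is a foliation $a\ga$ with $a>0$ and $\ga\in\mc S$. Weighted curves are dense in $\mc{MF}$, and they remain dense if finitely many elements of $\mc S$ are excluded.

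Curves $\ga_1,\dots,\ga_p$ \emph{fill} if every nonzero foliation has positive intersection number with one of them. In that case $F\mapsto\sum_j i(F,\ga_j)$ is a proper function on $\mc{MF}$. We call a subset of $\mc{MF}$ \emph{bounded} if its closure is compact. Thus a subset is bounded exactly when its intersection numbers with some finite filling set of curves are bounded.

\subsection{Quadratic differentials and Teichm\"uller rays}
The space $\mc T(S)$ is a manifold of real dimension $2\xi$. The metric $d$ is geodesic and its closed balls are compact.

For $X\in\mc T(S)$, the integrable holomorphic quadratic differentials on $X$ form a complex vector space $Q(X)$ of dimension $\xi$, with norm $\|q\|=\int_X|q|$. Each $F\in\mc{MF}$ is the vertical foliation of a unique $q\in Q(X)$, which depends continuously on $F$ \cite{HM}. A closed path homotopic to a curve $\ga$ has length at least $i(F,\ga)$ in the metric $|q|^{1/2}$. If $F\neq0$, the differential $q$ determines a unit speed geodesic ray $X(t)$ from $X$, along which the vertical leaves are contracted.

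\subsection{Extremal length and annuli}
The extremal length $\Ext_X(\ga)$ of a curve is the supremum of $L_\rho(\ga)^2/\Area(\rho)$ over conformal metrics $\rho$, where $L_\rho(\ga)$ is the infimum of the lengths in the homotopy class. If $X$ contains an embedded flat cylinder of circumference $\ell$ and height $a$ with core $\ga$, then
\begin{equation}\label{eq:annulus}
\Ext_X(\ga)\leq \ell/a .
\end{equation}
Extremal length extends to a continuous function on $\mc T(S)\times\mc{MF}$ which is homogeneous of degree two in the foliation \cite{Ke}. If $q\in Q(X)$ has vertical foliation $F$, then $\Ext_X(F)=\|q\|$, and $\Ext_{X(t)}(F)=e^{-2t}\Ext_X(F)$ along the ray of $q$.

We use two standard formulas. The first is Kerckhoff's \cite{Ke}. The second is Minsky's inequality \cite{Mi1} together with its case of equality \cite{GM}:
\begin{align}
d(X,Y)&=\frac12\log\sup_{F\neq0}\frac{\Ext_Y(F)}{\Ext_X(F)},\label{eq:kerck}\\
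\Ext_X(F)&=\sup_{G\neq0}\frac{i(F,G)^2}{\Ext_X(G)}.\label{eq:dual}
\end{align}
Both suprema are attained, and both are unchanged if they are taken over $\mc S$. Combining them gives
\begin{equation}\label{eq:dist}
e^{d(X,Y)}=\max\{\,i(F,G):\Ext_X(F)\leq 1,\ \Ext_Y(G)\leq1\,\}.
\end{equation}

\begin{lem}\label{compact}
If $\ga_1,\dots,\ga_p$ fill and $C>0$, the set of $X$ with $\Ext_X(\ga_j)\leq C$ for all $j$ is compact.
\end{lem}
\begin{proof}
Fix $X_0$. By homogeneity and compactness there is $b>0$ with $\max_j i(F,\ga_j)^2\geq b\Ext_{X_0}(F)$ for all $F$. For $X$ in the set, \eqref{eq:dual} gives $\Ext_X(F)\geq (b/C)\Ext_{X_0}(F)$. So the set is bounded by \eqref{eq:kerck}, and it is closed.
\end{proof}

We also need the growth of extremal length along a ray with one cylinder. This was computed by Kerckhoff \cite{Ke}. The statement for all $F\in\mc{MF}$ is a special case of the main asymptotic formula of Walsh \cite{Wa}.

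\begin{thm}\label{walsh}
Let $X_\al(t)$ be the ray from $X$ whose vertical foliation is the curve $\al$. Then for every $F\in\mc{MF}$,
$$\lim_{t\to\infty}e^{-2t}\Ext_{X_\al(t)}(F)=\frac{i(\al,F)^2}{\Ext_X(\al)}.$$
\end{thm}

The left side is non-increasing in $t$, by \eqref{eq:kerck}. By Dini's theorem the convergence is therefore uniform on bounded subsets of $\mc{MF}$.

\subsection{Injective metric spaces}
\begin{df}
A metric space is \emph{injective} if, whenever points $x_j$ and numbers $r_j\geq0$ satisfy $d(x_j,x_k)\leq r_j+r_k$ for all $j,k$, the closed balls $B(x_j,r_j)$ have a common point. An \emph{injective hull} of $M$ is an injective space containing $M$ isometrically, in which no proper injective subspace contains $M$.
\end{df}

A space is injective if and only if every $1$-Lipschitz map into it, from a subset of any metric space, has a $1$-Lipschitz extension to the whole space \cite{AP}. The injective hull is unique up to isometry \cite{Is}.

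Let $\mc A$ be the convex set of all functions $f:\mc S\to\R$ that satisfy \eqref{eq:admissible}, with the convention $\log0=-\infty$. For $f\in\mc A$ put
$$f^*(\al)=\sup_{\be\in\mc S}\big(\log i(\al,\be)-f(\be)\big),\qquad K_f=\{e^{-f(\be)}\be:\be\in\mc S\}\subset\mc{MF}.$$
Then $-\infty<f^*\leq f$. Lowering $f$ to $f^*$ at a single curve preserves \eqref{eq:admissible}, so $f$ is minimal exactly when $f=f^*$. Thus $\mc E(S)=\{f\in\mc A:f=f^*\}$. Directly from the definition,
\begin{equation}\label{eq:reverse}
f\leq h+M\quad\text{implies}\quad h^*\leq f^*+M .
\end{equation}
Any two elements of $K_f$ have intersection number at most $1$. Since $K_f$ contains multiples of a filling set of curves, it is bounded.

We write $f_X=\frac12\log\Ext_X$, and $\|\cdot\|_\infty$ for the sup norm. The retraction in the next lemma is Dress's construction; compare \cite[Section 3]{La}.

\begin{lem}\label{retract}
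\begin{enumerate}
\item For $f,h\in\mc E(S)$ we have $\|f-h\|_\infty=\sup(f-h)<\infty$. The map $X\mapsto f_X$ is an isometric embedding of $\mc T(S)$ in $\mc E(S)$.
\item There is a map $P:\mc A\to\mc E(S)$ which commutes with mapping classes, is the identity on $\mc E(S)$, and satisfies
$$Pf\leq f,\qquad \|Pf-Ph\|_\infty\leq\|f-h\|_\infty .$$
\item $\mc E(S)$ is injective.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By \eqref{eq:reverse}, $\sup(f-h)=\sup(h-f)$ for $f,h\in\mc E(S)$. Formula \eqref{eq:dual} says that $f_X\in\mc E(S)$, and \eqref{eq:kerck} says that $X\mapsto f_X$ is isometric. Since $K_f$ is bounded, $\sup(f_X-f)<\infty$. So all distances in $\mc E(S)$ are finite.

(2) Let $f_0=f$ and $f_{k+1}=\frac12(f_k+f_k^*)$. If $f_k\in\mc A$, then $f_k(\al)+f_k^*(\be)$ and $f_k^*(\al)+f_k(\be)$ are both at least $\log i(\al,\be)$, so $f_{k+1}\in\mc A$. The sequence decreases, and $f_k\geq f_k^*\geq f^*$. Hence it has a pointwise limit $Pf\in\mc A$.

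We have $f_k^*=2f_{k+1}-f_k\to Pf$, while $f_k^*\leq (Pf)^*\leq Pf$. Thus $Pf=(Pf)^*$. Each step of the iteration commutes with mapping classes, fixes $\mc E(S)$, and does not increase distances, by \eqref{eq:reverse}. The same then holds for $P$.

(3) Let $f_j\in\mc E(S)$ satisfy $\|f_j-f_k\|_\infty\leq r_j+r_k$, and put $h=\inf_j(f_j+r_j)$. This is finite, since $h\geq f_k-r_k$ for any $k$. It lies in $\mc A$, because
$$f_j(\al)+r_j+f_k(\be)+r_k\geq f_k(\al)+f_k(\be)\geq\log i(\al,\be).$$
Now $Ph\leq f_j+r_j$, so $\|Ph-f_j\|_\infty\leq r_j$ by (1).
\end{proof}

From now on we regard $\mc T(S)$ as a subset of $\mc E(S)$ and write $d$ for the metric on both.

\section{Lemmas relating intersection number, extremal length and area}

The first lemma builds a conformal structure out of a system of weighted curves.

\begin{lem}\label{rect}
Let $\ga_1,\dots,\ga_p$ be distinct curves which fill. There is a continuous map $a\mapsto X(a)$ from $(0,\infty)^p$ to $\mc T(S)$, and a flat cone metric on each $X(a)$, with the following properties. Write $F_j=a_j\ga_j$.
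\begin{enumerate}
\item $X(a)$ contains an embedded flat cylinder $A_j$ with core $\ga_j$, height $a_j$ and area $\sum_k i(F_j,F_k)$.
\item For $j\neq k$ the set $A_j\cap A_k$ has area $i(F_j,F_k)$. No point lies in three of the cylinders.
\item $\Ext_{X(a)}(F_j)\leq\sum_k i(F_j,F_k)$.
\end{enumerate}
\end{lem}
\begin{proof}
Realize the curves as geodesics of a hyperbolic metric, and perturb them slightly to remove triple points. Then $\ga_j$ and $\ga_k$ cross in $i(\ga_j,\ga_k)$ points. The union is a connected four-valent graph whose complementary regions are disks and once punctured disks.

Consider the dual cell decomposition of the closed surface obtained by filling in the punctures. It has a quadrilateral for each crossing and a vertex for each complementary region. We place the vertex at the puncture if the region has one. Each edge of the decomposition crosses exactly one $\ga_j$, and we give it length $a_j$. Opposite sides of a quadrilateral then have equal length, so we may make each quadrilateral a Euclidean rectangle.

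The resulting flat cone metric defines the point $X(a)$. For two values of $a$, the map which is affine on each rectangle has dilatation tending to $1$ as the values approach each other. This proves continuity.

Let $A_j$ be the union of the open rectangles and open edges crossed by $\ga_j$. As $\ga_j$ is simple, it passes through each of them once. So $A_j$ is an embedded cylinder which misses the vertices. Its height is $a_j$ and its circumference is $\sum_k a_k\,i(\ga_j,\ga_k)$. The set $A_j\cap A_k$ consists of $i(\ga_j,\ga_k)$ open rectangles, each of area $a_ja_k$. This gives (1) and (2), and (3) follows from \eqref{eq:annulus}.
\end{proof}

Next we bound the number of pairs of foliations that can cross each other while nearly missing all the rest.

\begin{lem}\label{pairs}
There do not exist foliations $F_0,G_0,\dots,F_\xi,G_\xi$ such that $i(F_j,G_j)=1$ for all $j$, while the intersection number of every other pair among them is less than $1/(32\xi)$.
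\end{lem}
\begin{proof}
Suppose they exist. After approximating and rescaling, we may assume that they are multiples of $2\xi+2$ distinct curves. Add further curves until the system fills, and give the new curves very small weights. Each $F_j$ or $G_j$ then has total intersection number at most $1/16$ with the weighted curves other than its partner.

Let $X$ be the surface given by Lemma~\ref{rect}. Let $A_j$ be the cylinder of $F_j$, and let $R_j$ be its intersection with the cylinder of $G_j$. The sets $R_0,\dots,R_\xi$ are disjoint, and
$$\Area (R_j)=1,\qquad \Area(A_j\setminus R_j)\leq 1/16 .$$
Let $q_j\in Q(X)$ have vertical foliation $G_j$. Then $\|q_j\|=\Ext_X(G_j)\leq 17/16$.

We claim that more than half of the mass of $|q_j|$ lies in $R_j$. Write $F_j=a\ga$, and let $\rho$ be the ratio of the metric $|q_j|^{1/2}$ to the flat metric. Each core circle of $A_j$ has $q_j$-length at least $i(G_j,\ga)=1/a$. Integrating over the height $a$ of the cylinder gives $\int_{A_j}\rho\geq1$, where the integral is taken with respect to the flat area. Apply the Cauchy--Schwarz inequality on $R_j$ and on $A_j\setminus R_j$ separately. We obtain
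$$1\leq\Big(\int_{R_j}|q_j|\Big)^{1/2}+\frac14\|q_j\|^{1/2}.$$
If the claim failed, the right side would be at most
$$\sqrt{17/16}\,\Big(\frac1{\sqrt2}+\frac14\Big)<1 .$$
This proves the claim.

For complex numbers $\lambda_j$, not all zero, it follows that
$$\Big\|\sum_j\lambda_jq_j\Big\|\geq\sum_j\int_{R_j}\Big(|\lambda_jq_j|-\sum_{k\neq j}|\lambda_kq_k|\Big)\geq\sum_j|\lambda_j|\Big(\int_{R_j}|q_j|-\int_{X\setminus R_j}|q_j|\Big)>0 .$$
So $q_0,\dots,q_\xi$ are linearly independent. This is impossible, since $Q(X)$ has dimension $\xi$.
\end{proof}

The following example will show that the constant in Theorem~\ref{helly} has to grow with the genus.

\begin{lem}\label{lower}
Let $p\geq2$ be a power of two with $p^2\leq4g$. There are curves $\al_1,\dots,\al_p$ on $S$, any two of which intersect once, such that
$$\max_j\Ext_X(\al_j)\geq\sqrt{p-1}\qquad\text{for every }X\in\mc T(S).$$
\end{lem}
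\begin{proof}
There is a skew-symmetric $p\times p$ matrix $\Omega$, with entries $\pm1$ off the diagonal, such that $\Omega^T\Omega=(p-1)I$. To obtain one, start with the $1\times1$ zero matrix and repeatedly replace $\Omega$ by
$$\begin{pmatrix}\Omega&\Omega+I\\ \Omega-I&-\Omega\end{pmatrix}.$$

Take $p$ oriented circles and identify one point of the $j$-th with one point of the $k$-th, for each pair $j<k$, using distinct points for distinct pairs. Thicken this graph to an oriented surface in which the two circles cross with sign $\Omega_{jk}$. The surface is connected, has nonempty boundary, and has Euler characteristic $-p(p-1)/2$. So its genus is at most $(p^2-p+2)/4\leq g$, and it embeds in $S$. Let $\al_j$ be the images of the circles.

Given $X$, fill in the punctures and let $\omega_j$ be the real harmonic $1$-form dual to $\al_j$. Then $\int\omega_j\wedge\omega_k=\Omega_{jk}$, and the period of $*\omega_j$ over $\al_j$ has absolute value $\|\omega_j\|_2^2$. Using $|\omega_j|$ as a test metric gives Accola's inequality $\Ext_X(\al_j)\geq\|\omega_j\|_2^2$ \cite{Ac}.

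Put $\zeta_j=\sum_k\Omega_{jk}\omega_k$. Then $\sum_j\|\zeta_j\|_2^2=(p-1)\sum_j\|\omega_j\|_2^2$, and so by the Cauchy--Schwarz inequality
$$p(p-1)=\sum_j\int\omega_j\wedge\zeta_j\leq\sqrt{p-1}\,\sum_j\|\omega_j\|_2^2\leq p\sqrt{p-1}\,\max_j\Ext_X(\al_j).\qedhere$$
\end{proof}

The last lemma of this section recovers a point of $\mc E(S)$ from its distances to points of $\mc T(S)$.

\begin{lem}\label{far}
Let $f,h\in\mc E(S)$ and $M\in\R$. If $d(h,Y)\leq d(f,Y)+M$ for all $Y\in\mc T(S)$, then $h\leq f+M$.
\end{lem}
\begin{proof}
Fix $X\in\mc T(S)$ and $\al\in\mc S$, and let $X_\al(t)$ be the ray in Theorem~\ref{walsh}. By Lemma~\ref{retract}(1),
$$e^{d(f,X_\al(t))-t}=\sup_{F\in K_f}e^{-t}\Ext_{X_\al(t)}(F)^{1/2}.$$
Since $K_f$ is bounded, the convergence in Theorem~\ref{walsh} is uniform on it. So the right side tends to
$$\sup_{F\in K_f}\frac{i(\al,F)}{\Ext_X(\al)^{1/2}}=e^{f^*(\al)-f_X(\al)}.$$
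Thus $d(f,X_\al(t))-t\to f(\al)-f_X(\al)$, and likewise for $h$. The hypothesis now gives $h(\al)\leq f(\al)+M$.
\end{proof}

\section{Extremal lengths of families of foliations}

If every member of a family of foliations has extremal length at most $1$ on some surface, then by \eqref{eq:dual} any two members have intersection number at most $1$. Theorems~\ref{helly}, \ref{convex} and \ref{hull} rest on the following converse.

\begin{prp}\label{short}
Let $K\subset\mc{MF}$ be a bounded set such that $i(F,G)\leq1$ for all $F,G\in K$. Then there is $X\in\mc T(S)$ with
$$\Ext_X(F)\leq2\xi\qquad\text{for all }F\in K.$$
\end{prp}

\begin{proof}
Suppose first that $K=\{F_1,\dots,F_p\}$ consists of multiples of distinct curves which fill. Fix $\e>0$. We show that some $X$ satisfies $\Ext_X(F_j)\leq2\xi+\e$ for all $j$. If not, the open sets
$$U_j=\{X:\Ext_X(F_j)>2\xi+\e\}$$
cover $\mc T(S)$. As $\mc T(S)$ has covering dimension $2\xi$, there are open sets $V_j\subset U_j$ which still cover, and such that no point lies in more than $2\xi+1$ of them. A partition of unity subordinate to the $V_j$ is a continuous map
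$$\psi:\mc T(S)\to\Delta=\Big\{w\in\R^p:w_j\geq0,\ \sum_j w_j=1\Big\}.$$
At most $2\xi+1$ coordinates of $\psi(X)$ are nonzero, and $\psi_j(X)>0$ implies $X\in U_j$.

Choose $\eta>0$ with $(2\xi+1)p\eta<\e$. For $w\in\Delta$, let $Y(w)$ be the surface which Lemma~\ref{rect} associates to the weighted curves $(w_j+\eta)F_j$. It depends continuously on $w$. Dividing the inequality of Lemma~\ref{rect}(3) by $(w_j+\eta)^2$ gives
\begin{equation}\label{eq:weights}
\Ext_{Y(w)}(F_j)\leq\sum_{k\neq j}\frac{w_k+\eta}{w_j+\eta}\,i(F_j,F_k)\leq\frac{1-w_j+p\eta}{w_j+\eta}.
\end{equation}

By Brouwer's theorem there is $w\in\Delta$ with $\psi(Y(w))=w$. This $w$ has at most $2\xi+1$ nonzero coordinates, so $w_j\geq1/(2\xi+1)$ for some $j$. For that index, $Y(w)\in U_j$. On the other hand, \eqref{eq:weights} gives
$$\Ext_{Y(w)}(F_j)\leq2\xi+(2\xi+1)p\eta<2\xi+\e .$$
This contradiction proves the assertion.

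Now let $K$ be arbitrary. Since $K$ is bounded, we can add to it small multiples of a finite filling set of curves without destroying the hypothesis. Call the set of these weighted curves $K_0$.

Let $K_1$ be a finite set with $K_0\subset K_1\subset K$. Approximate the elements of $K_1\setminus K_0$ by multiples of distinct new curves, so closely that all intersection numbers are at most $1+\e$. After rescaling, the first part of the proof gives a surface on which $K_0$ and the approximating curves have extremal length at most $(1+\e)(2\xi+\e)$. By Lemma~\ref{compact} these surfaces remain in a compact set as $\e\to0$ and the approximations converge. Passing to a limit, we see that
$$\{X:\Ext_X(F)\leq2\xi\text{ for all }F\in K_1\}$$
is nonempty. These sets are compact, again by Lemma~\ref{compact}, and they have the finite intersection property as $K_1$ varies. So they have a common point.
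\end{proof}

\begin{proof}[Proof of Theorem~\ref{hull}]
By Lemma~\ref{retract}, $\mc E(S)$ is injective and contains $\mc T(S)$ isometrically. Let $f\in\mc E(S)$. Proposition~\ref{short}, applied to $K_f$, gives $X$ with
$$e^{-2f(\be)}\Ext_X(\be)\leq2\xi\qquad\text{for all }\be\in\mc S.$$
That is, $f_X\leq f+c$. By Lemma~\ref{retract}(1), $d(f,X)\leq c$.

Suppose that $\mc E'\subset\mc E(S)$ is injective and contains $\mc T(S)$. Then there is a $1$-Lipschitz retraction $R:\mc E(S)\to\mc E'$. For $f\in\mc E(S)$ and $Y\in\mc T(S)$ we have $d(Rf,Y)\leq d(f,Y)$. So $Rf\leq f$ by Lemma~\ref{far}, and $Rf=f$ because $f$ is minimal. Hence $\mc E'=\mc E(S)$.
\end{proof}

For the remaining proofs, choose for each $f\in\mc E(S)$ a point $N(f)\in\mc T(S)$ with $d(f,N(f))\leq c$. We take $N$ to be the identity on $\mc T(S)$.

\begin{proof}[Proof of Theorem~\ref{helly}]
Since $\mc E(S)$ is injective, some $f\in\mc E(S)$ satisfies $d(f,X_j)\leq r_j$ for all $j$. Take $Z=N(f)$.

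For the second statement, suppose that the theorem holds with a constant $c'$. Let $p$ be the largest power of two with $p^2\leq4g$. Then $p\geq 2$ and $p>\sqrt g$, so $p-1\geq\sqrt{g/4}$. Let $\al_1,\dots,\al_p$ be given by Lemma~\ref{lower}.

Fix $X_0$, and choose $M\geq0$ with $M\geq f_{X_0}(\al_j)$ for all $j$. Define $h$ to be $0$ on the $\al_j$ and $f_{X_0}+M$ on all other curves. Then $h\in\mc A$, and $f=Ph$ satisfies $f(\al_j)\leq0$.

The points $Y\in\mc T(S)$, with the radii $d(f,Y)$, satisfy the hypothesis of the theorem by the triangle inequality. So there is $Z\in\mc T(S)$ with $d(Z,Y)\leq d(f,Y)+c'$ for all $Y$. By Lemma~\ref{far}, $f_Z\leq f+c'$. Therefore
$$e^{2c'}\geq\max_j\Ext_Z(\al_j)\geq\sqrt{p-1}\geq(g/4)^{1/4}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{convex}]
Since $\mc A$ is convex, we may define
$$\tau_{XY}(s)=P\big((1-s)f_X+sf_Y\big),\qquad \sigma_{XY}(s)=N(\tau_{XY}(s)).$$
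The endpoints are $X$ and $Y$. As $P$ does not increase distances,
\begin{align*}
d(\tau_{XY}(s),\tau_{XY}(s'))&\leq|s-s'|\,d(X,Y),\\
d(\tau_{XY}(s),\tau_{X'Y'}(s))&\leq(1-s)\,d(X,X')+s\,d(Y,Y').
\end{align*}
The first inequality is an equality, by the triangle inequality. Also $\phi\,\tau_{XY}=\tau_{\phi X,\phi Y}$. Since $N$ moves points by at most $c$, we obtain (i), (ii) and (iv).

For $Z=\sigma_{XY}(s)$ we have
$$f_Z\leq\tau_{XY}(s)+c\leq(1-s)f_X+sf_Y+c .$$
This is (iii) for curves. It extends to all foliations by homogeneity and continuity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rays}]
Fix a non-principal ultrafilter on the positive integers. For a ray $X(t)$, let $X^\natural(t)$ be the limit along the ultrafilter of $\sigma_{X(0)X(T)}(t/T)$ as $T\to\infty$. It exists because, by Theorem~\ref{convex}(i), these points lie in the compact ball of radius $t+2c$ about $X(0)$. The three inequalities are the limits of (i), (iii) and (ii). For the second one we use $\Ext_{X(T)}(F)=e^{-2T}\Ext_{X(0)}(F)$.
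\end{proof}

\begin{proof}[Proof of Corollary~\ref{three}]
For (i), apply Theorem~\ref{helly} with all radii equal to $D/2$. For (ii), extend the map to a $1$-Lipschitz map into $\mc E(S)$ and compose with $N$.

For (iii), let $|\phi|$ denote word length in the group generated by $\Sigma$. There is $M\geq0$ such that $d(X_0,\phi X_0)\leq r|\phi|+M$ for every $\phi$ in this group. Hence $d(\phi X_0,\phi'X_0)\leq r|\phi|+r|\phi'|+M$. As in the proof of Lemma~\ref{retract}(3), the function
$$h=\inf_\phi\,\big(f_{\phi X_0}+r|\phi|+M\big)$$
lies in $\mc A$. Multiplying by an element of $\Sigma$ changes word length by at most $1$, so $\|\phi h-h\|_\infty\leq r$ for $\phi\in\Sigma$. The same holds for $Ph$, by Lemma~\ref{retract}(2). Take $X=N(Ph)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rank}]
Let $J=\{\pm1,\dots,\pm(\xi+1)\}$. Suppose that the inequality fails for points $X_j$, $j\in J$, and write $d_{jk}=d(X_j,X_k)$. Since $2\delta=|J|\log(32\xi)$ and there are finitely many permutations, there is $\kappa>\log(32\xi)$ such that
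$$\sum_j d_{j,-j}>\sum_j d_{j,\pi(j)}+|J|\kappa\qquad\text{for all }\pi\neq-\mathrm{id}.$$
Put $b_{j,-j}=d_{j,-j}$, and $b_{jk}=d_{jk}+\kappa$ for $k\neq-j$. Then $-\mathrm{id}$ maximizes $\sum_j b_{j,\pi(j)}$ among all permutations. By linear programming duality for the assignment problem, there are real numbers $v_j,w_j$ with $v_j+w_k\geq b_{jk}$ for all $j,k$, and with equality when $k=-j$. The matrix $(b_{jk})$ is symmetric, so $u_j=\frac12(v_j+w_j)$ satisfies
$$u_j+u_{-j}=d_{j,-j},\qquad u_j+u_k\geq d_{jk}+\kappa\quad(k\neq-j).$$

By \eqref{eq:dist} there are foliations $H_j$ with $\Ext_{X_j}(H_j)\leq1$ and $i(H_j,H_{-j})=e^{d_{j,-j}}$. The same formula gives $i(H_j,H_k)\leq e^{d_{jk}}$ for all $j,k$. The foliations $F_j=e^{-u_j}H_j$ therefore satisfy
$$i(F_j,F_{-j})=1,\qquad i(F_j,F_k)\leq e^{-\kappa}<\frac1{32\xi}\quad(k\neq-j).$$
This contradicts Lemma~\ref{pairs}.

For the second statement we use Minsky's product regions theorem \cite{Mi2}. It implies that shrinking the curves of a pants decomposition, with the twist parameters fixed, gives a map from $[0,\infty)^\xi$ with the sup metric to $\mc T(S)$ which changes distances by at most a constant $C$. Given $L>0$, take the images of the $2\xi$ points $(L,\dots,L)\pm Le_j$, where $e_1,\dots,e_\xi$ is the standard basis. Opposite points are at distance at least $2L-C$, and all other pairs are at distance at most $L+C$. A permutation other than $-\mathrm{id}$ differs from it in at least two places, so it lowers the sum of the distances by at least $2L-4\xi C$. As $L$ is arbitrary, $\mc T(S)$ is not $(\xi-1,\delta)$-hyperbolic for any $\delta$.
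\end{proof}

\begin{thebibliography}{AGPS}

\bibitem[Ac]{Ac} R. Accola, \emph{Differentials and extremal length on Riemann surfaces}, Proc. Nat. Acad. Sci. USA 46 (1960).

\bibitem[AGPS]{AGPS} T. Aougab, J. Gaster, P. Patel and J. Sapir, \emph{Building hyperbolic metrics suited to closed curves and applications to lifting simply}, Math. Res. Lett. 24 (2017).

\bibitem[AP]{AP} N. Aronszajn and P. Panitchpakdi, \emph{Extension of uniformly continuous transformations and hyperconvex metric spaces}, Pacific J. Math. 6 (1956).

\bibitem[Bo1]{Bo1} B. Bowditch, \emph{Intersection numbers and the hyperbolicity of the curve complex}, J. Reine Angew. Math. 598 (2006).

\bibitem[Bo2]{Bo2} B. Bowditch, \emph{Large-scale rank and rigidity of the Teichm\"uller metric}, J. Topol. 9 (2016).

\bibitem[BF]{BF} E. Breuillard and K. Fujiwara, \emph{On the joint spectral radius for isometries of non-positively curved spaces and uniform growth}, Ann. Inst. Fourier 71 (2021).

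\bibitem[Dr]{Dr} A. Dress, \emph{Trees, tight extensions of metric spaces, and the cohomological dimension of certain groups}, Adv. Math. 53 (1984).

\bibitem[DMS]{DMS} M. Durham, Y. Minsky and A. Sisto, \emph{Stable cubulations, bicombings, and barycenters in mapping class groups}, Geom. Topol. 27 (2023).

\bibitem[FR]{FR} M. Fortier Bourque and K. Rafi, \emph{Non-convex balls in the Teichm\"uller metric}, J. Differential Geom. 110 (2018).

\bibitem[GM]{GM} F. Gardiner and H. Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. 16 (1991).

\bibitem[Ha]{Ha} T. Haettel, \emph{Injective metrics on buildings and symmetric spaces}, Bull. Lond. Math. Soc. 54 (2022).

\bibitem[HHP]{HHP} T. Haettel, N. Hoda and H. Petyt, \emph{Coarse injectivity, hierarchical hyperbolicity and semihyperbolicity}, Geom. Topol. 27 (2023).

\bibitem[HM]{HM} J. Hubbard and H. Masur, \emph{Quadratic differentials and foliations}, Acta Math. 142 (1979).

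\bibitem[Is]{Is} J. Isbell, \emph{Six theorems about injective metric spaces}, Comment. Math. Helv. 39 (1964).

\bibitem[Iv]{Iv} N. Ivanov, \emph{Isometries of Teichm\"uller spaces from the point of view of Mostow rigidity}, in Topology, Ergodic Theory, Real Algebraic Geometry, Amer. Math. Soc. Transl. Ser. 2, 202 (2001).

\bibitem[JL]{JL} M. J\o rgensen and U. Lang, \emph{A combinatorial higher-rank hyperbolicity condition}, preprint (2022).

\bibitem[Ke]{Ke} S. Kerckhoff, \emph{The asymptotic geometry of Teichm\"uller space}, Topology 19 (1980).

\bibitem[Kr]{Kr} S. Kravetz, \emph{On the geometry of Teichm\"uller spaces and the structure of their modular groups}, Ann. Acad. Sci. Fenn. Ser. A I 278 (1959).

\bibitem[La]{La} U. Lang, \emph{Injective hulls of certain discrete metric spaces and groups}, J. Topol. Anal. 5 (2013).

\bibitem[LM]{LM} A. Lenzhen and H. Masur, \emph{Criteria for the divergence of pairs of Teichm\"uller geodesics}, Geom. Dedicata 144 (2010).

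\bibitem[LR]{LR} A. Lenzhen and K. Rafi, \emph{Length of a curve is quasi-convex along a Teichm\"uller geodesic}, J. Differential Geom. 88 (2011).

\bibitem[Ma]{Ma} H. Masur, \emph{On a class of geodesics in Teichm\"uller space}, Ann. of Math. 102 (1975).

\bibitem[MW]{MW} H. Masur and M. Wolf, \emph{Teichm\"uller space is not Gromov hyperbolic}, Ann. Acad. Sci. Fenn. Ser. A I Math. 20 (1995).

\bibitem[Mi1]{Mi1} Y. Minsky, \emph{Teichm\"uller geodesics and ends of hyperbolic $3$-manifolds}, Topology 32 (1993).

\bibitem[Mi2]{Mi2} Y. Minsky, \emph{Extremal length estimates and product regions in Teichm\"uller space}, Duke Math. J. 83 (1996).

\bibitem[Ra]{Ra} K. Rafi, \emph{Hyperbolicity in Teichm\"uller space}, Geom. Topol. 18 (2014).

\bibitem[Th]{Th} W. Thurston, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. 19 (1988).

\bibitem[Wa]{Wa} C. Walsh, \emph{The asymptotic geometry of the Teichm\"uller metric}, Geom. Dedicata 200 (2019).

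\end{thebibliography}

\end{document}
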